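\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\gw}{\omega}
\newcommand{\del}{\partial}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}

\begin{document}

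\title[The foliation and rigidity of weak geodesics]{The foliation and rigidity of weak geodesics in the space of K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a polarized K\"ahler class, the weak geodesic joining two potentials of finite $K$-energy is swept out by holomorphic curves along which it is harmonic, up to a set of zero Monge--Amp\`ere measure. For smooth endpoints these curves are almost everywhere unique, and their ramification is bounded by the rate at which Calabi flow contracts the distance between the endpoints. We deduce that such a geodesic is determined by its initial velocity, and that Calabi flow strictly decreases the distance between two metrics unless they differ by an automorphism.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^{2n},\gw,J)$ be a compact K\"ahler manifold which is \emph{polarized}, meaning that $\gw$ is the curvature form of a Hermitian metric $h$ on a holomorphic line bundle $L$. Write $dd^c=\frac{\sqrt{-1}}{2\pi}\del\bar\del$, and let $\HH$ be the set of smooth functions $\phi$ with $\gw_\phi:=\gw+dd^c\phi>0$. Put $V=\int_M\gw^n$ and $\MA(\phi)=V^{-1}\gw_\phi^n$. Let $s_\phi$ be the scalar curvature of $\gw_\phi$ and $\bar s$ its average. The \emph{Calabi flow}
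\begin{align*}
\frac{\del\phi}{\del\tau}=s_\phi-\bar s
\end{align*}
is the downward gradient flow of the $K$-energy $\nu$ for the Mabuchi distance $d$. Streets \cite{SMM,Streets} extended it to the completion $\bar\HH$ as a \emph{$K$-energy minimizing movement} (KEMM). The large time behavior of this extension is described in \cite{BDL}, and the extension is needed, since smooth solutions can become singular \cite{OpenAI}.

This theory rests on the geodesics of $\bar\HH$. Given a geodesic $u_t$, $0\le t\le1$, set $U(x,z)=u_t(x)$, where $z=t+iy$ lies in the strip $\Sigma=\{0<t<1\}$. By Semmes \cite{Semmes} and Donaldson \cite{Donaldson}, the geodesic equation is
\begin{align}\label{HCMA}
\gw+dd^cU\geq0,\qquad(\gw+dd^cU)^{n+1}=0.
\end{align}
If $U$ is $C^3$ and every $\gw_{u_t}$ is positive, the kernel of $\gw+dd^cU$ integrates to a foliation by holomorphic curves \cite{BK}. However, even for smooth endpoints $U$ is only $C^{1,1}$ in general \cite{Chen,CTW,LV,DL}, and then the kernel is merely a measurable distribution. The main result of this paper is that the holomorphic curves exist nonetheless.

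\begin{defn}
Let $Q\subset\Sigma$ be a domain. A \emph{leaf} over $Q$ is a holomorphic map $f:Q\to M$ such that $z\mapsto U(f(z),z)$ is locally integrable and
\begin{align*}
f^*\gw+dd^c\,U(f(z),z)=0 .
\end{align*}
A \emph{leaf measure} over $Q$ is a Borel measure $\mu$ on the space of holomorphic maps $Q\to M$ which is concentrated on leaves and satisfies $(\ev_z)_*\mu\le\MA(u_t)$ for every $z=t+iy\in Q$. Here $\ev_z(f)=f(z)$. The total mass $|\mu|$ is at most $1$.
\end{defn}

\begin{thm}\label{folthm}
Let $(M^{2n},\gw,J)$ be a polarized K\"ahler manifold, and let $u_t$ be the geodesic joining two points of $\bar\HH$ of finite $K$-energy. Given $0<a<b<1$ there is a constant $C$ such that for every $\ell>0$ there is a leaf measure $\mu$ over $(a,b)\times(-\ell,\ell)$ with
\begin{align*}
|\mu|\geq1-C\ell .
\end{align*}
In particular, for every $t\in(0,1)$ and $\MA(u_t)$-almost every $x\in M$ there is a leaf with $f(t)=x$.
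\end{thm}

\noindent A KEMM has finite $K$-energy at positive times, by the evolution variational inequality in \cite[\S2]{Streets}. Hence we have:

\begin{cor}
The conclusion of Theorem \ref{folthm} holds for the geodesic joining any two $K$-energy minimizing movements at any positive time.
\end{cor}

For smooth endpoints the constant has a dynamical meaning. Given $\phi_0,\phi_1\in\HH$ joined by $u_t$, set
\begin{align*}
\BB(\phi_0,\phi_1)=d\nu_{\phi_1}(\dot u_1)-d\nu_{\phi_0}(\dot u_0).
\end{align*}
By the first variation formula for distance \cite{Chen}, if both endpoints move by Calabi flow then
\begin{align}\label{contraction}
\frac12\frac{d}{d\tau}d^2(\phi_0,\phi_1)=-\BB(\phi_0,\phi_1).
\end{align}

\begin{thm}\label{smooththm}
Let $(M^{2n},\gw,J)$ be a polarized K\"ahler manifold, and let $u_t$ be the geodesic joining $\phi_0,\phi_1\in\HH$.
\begin{enumerate}
\item For every $\ell>0$ there is a leaf measure $\mu$ over $(0,1)\times(-\ell,\ell)$ with
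\begin{align*}
|\mu|\geq1-\frac{n^2+n+2}{2\pi}\,\ell\,\BB(\phi_0,\phi_1).
\end{align*}
\item For every $t\in(0,1)$, exactly one germ of leaf passes through $\MA(u_t)$-almost every point of $M\times\{t\}$. The velocity $\dot u$ is constant along every leaf.
\end{enumerate}
\end{thm}

\begin{rmk}
The closest earlier work concerns (\ref{HCMA}) over a disc. Donaldson \cite{DonaldsonDiscs} proved that smooth foliated solutions persist under perturbation. Chen--Tian \cite{ChenTian} asserted a partial regularity theorem, with holomorphic discs through a dense set. Ross--Witt Nystr\"om \cite{RWN} then found boundary data for which such discs miss an open set. Our leaves are local in $z$, and we make no claim where $\MA(u_t)$ has no mass. For geodesics, Chen--Feldman--Hu \cite{CFH} obtained a foliation when the endpoints are close in a strong norm. We know of no earlier result producing leaves for arbitrary endpoints in all dimensions. The equation alone does not provide them: Dujardin \cite{Dujardin} constructed maximal plurisubharmonic functions in $\C^2$, of class $C^{1,\alpha}$ for all $\alpha<1$, whose currents are supported on sets containing no holomorphic disc.
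\end{rmk}

The leaves reduce the Cauchy problem for (\ref{HCMA}) to an ordinary differential equation on $M$. Uniqueness for this problem was proved for $C^3$ solutions by Rubinstein--Zelditch \cite{RZ}. We obtain it for weak geodesics.

\begin{thm}\label{cauchythm}
Let $(M^{2n},\gw,J)$ be a polarized K\"ahler manifold. Let $u_t$ and $\tilde u_t$ be the geodesics joining $\phi_0\in\HH$ to $\phi_1\in\HH$ and to $\tilde\phi_1\in\HH$. If $\dot u_0=\dot{\tilde u}_0$, then $\phi_1=\tilde\phi_1$.
\end{thm}

Calabi--Chen \cite{CalabiChen} showed that Calabi flow does not increase distance, and that it strictly shortens a smooth path unless the path comes from automorphisms. The second statement does not pass to distances, because minimizing paths need not be smooth. Theorem \ref{cauchythm} allows us to settle the equality case.

\begin{thm}\label{equalitythm}
Let $(M^{2n},\gw,J)$ be a polarized K\"ahler manifold and let $\phi_0,\phi_1\in\HH$. Then $\BB(\phi_0,\phi_1)=0$ if and only if $\dot u_0$ is smooth and its gradient with respect to $\gw_{\phi_0}$ is real holomorphic. In that case $\gw_{\phi_1}=g^*\gw_{\phi_0}$ for an automorphism $g$ isotopic to the identity.
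\end{thm}

\noindent Since $\BB\geq0$, equation (\ref{contraction}) gives:

\begin{cor}
Let $\phi_\tau$ and $\psi_\tau$ be smooth solutions of Calabi flow in a polarized class. Then $\frac{d}{d\tau}d^2(\phi_\tau,\psi_\tau)<0$ at every time at which $\gw_{\phi_\tau}$ and $\gw_{\psi_\tau}$ do not differ by an automorphism.
\end{cor}

\begin{rmk}
The polarization is essential to the method, and transcendental classes are not covered. We do not prove that $U$ is smooth near a leaf. The hypothesis $\BB=0$ is also stronger than the hypothesis that $\nu$ is affine along the geodesic, so the strict convexity question discussed in \cite{BB,Berman} is not settled here.
\end{rmk}

The proof approximates $U$ by the Bergman geodesics of Phong--Sturm \cite{PS} and intersects $n$ Gaussian random sections, as in Shiffman--Zelditch \cite{SZ}. The result is a random curve which is a branched cover of the $z$-plane. Its expected number of branch points is the second derivative of a quantized $K$-energy. This is a probabilistic form of Paul's expression of the $K$-energy through discriminants \cite{Paul}. It follows that the number of branch points per sheet stays bounded as the degree grows, so most sheets over a thin rectangle are graphs. Obtaining discs in a limit of curves by counting branch points is an idea from holomorphic dynamics \cite{BLS,DujardinP2,deThelin}.

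The paper is arranged as follows. In \S\ref{review} we collect background and compute the asymptotics of Bergman geodesics. Theorems \ref{folthm} and \ref{smooththm} are proved in \S\ref{folsec}, and Theorems \ref{cauchythm} and \ref{equalitythm} in \S\ref{rigsec}.

\section{Review of weak geodesics and their quantization}\label{review}

\subsection{The space of K\"ahler metrics}

Our conventions are $\Ric(\gw_\phi)=-dd^c\log\gw_\phi^n$ and $s_\phi=\tr_{\gw_\phi}\Ric(\gw_\phi)$. The distance $d$ comes from the norm of $L^2(\MA(\phi))$, and $d_1\le d$ from that of $L^1(\MA(\phi))$. For a closed real $(1,1)$-form $\theta$ let
\begin{align*}
E(\phi)=\frac1{(n+1)V}\sum_{j=0}^n\int_M\phi\,\gw_\phi^j\wedge\gw^{n-j},\qquad
E_\theta(\phi)=\frac1V\sum_{j=0}^{n-1}\int_M\phi\,\theta\wedge\gw_\phi^j\wedge\gw^{n-1-j}.
\end{align*}
The $K$-energy satisfies $d\nu_\phi(f)=-\int f(s_\phi-\bar s)\MA(\phi)$, and it is given by
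\begin{align}\label{chenformula}
\nu(\phi)=\int_M\log\frac{\gw_\phi^n}{\gw^n}\MA(\phi)+\bar sE(\phi)-E_{\Ric(\gw)}(\phi).
\end{align}
As in \cite{Streets}, it is extended to $\bar\HH$ by lower semicontinuity. Thus a point of finite $K$-energy is a $d$-limit of points of $\HH$ on which $\nu$ is bounded above.

Let $v$ be smooth on $M\times\C$ with $v_z\in\HH$, and let $\pi$ be the projection to $\C$. Put $\Omega_v=\gw+dd^cv$ and $\Theta_v=dd^c\log(\gw_{v_z}^n/\gw^n)-\Ric(\gw)$, as forms on $M\times\C$. Since $dd^c$ commutes with $\pi_*$,
\begin{gather}\label{push}
\begin{split}
\pi_*\Omega_v^{n+1}&=(n+1)V\,dd^cE(v_z),\qquad \pi_*(\gw\wedge\Omega_v^n)=V\,dd^cE_\gw(v_z),\\
\pi_*(\Theta_v\wedge\Omega_v^n)&=V\,dd^c(\nu-\bar sE)(v_z).
\end{split}
\end{gather}
For a function $g$ of $t$ alone, $dd^cg=\frac1{4\pi}g''\,dt\wedge dy$.

\begin{thm}[\cite{DarvasComp,DarvasGeom}]\label{darvas}
The space $\bar\HH$ is the finite energy class $\mathcal E^2$, and it is an NPC space. Its geodesics are the largest $y$-independent $\gw$-plurisubharmonic functions on $M\times\Sigma$ with the given boundary values, and $E$ is affine along them. Furthermore:
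\begin{enumerate}
\item $E$ is $1$-Lipschitz and $\MA$ is weakly continuous for $d_1$. If $u\le v$ then $d_1(u,v)=E(v)-E(u)$.
\item $d_1(u,v)$ is comparable to $\int|u-v|(\MA(u)+\MA(v))$.
\item On a $d_1$-bounded set, $\sup u$ and $E_\gw(u)$ are bounded. There is a continuous function $\Phi$ with $\Phi(0)=0$ such that $\int|u-v|\MA(w)\le\Phi(d_1(u,v))$ for all $u,v,w$ in the set.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Chen,CTW,BB}]\label{smoothgeod}
If $\phi_0,\phi_1\in\HH$, then $U$ is $C^{1,1}$ on $M\times\bar\Sigma$ and solves (\ref{HCMA}). The function $t\mapsto\nu(u_t)$, defined by (\ref{chenformula}), is continuous and convex, and its slopes lie between $d\nu_{\phi_0}(\dot u_0)$ and $d\nu_{\phi_1}(\dot u_1)$.
\end{thm}

\subsection{Bergman geodesics}

Take $k$ so large that $kL$ is very ample, and let $N=\dim H^0(M,kL)$. For $\phi\in\HH$, let $\Hilb(\phi)$ be the Hermitian form $\int|e|^2_{h^k}e^{-k\phi}\MA(\phi)$ on $H^0(M,kL)$. For a positive Hermitian form $H$ with orthonormal basis $e_j$, put
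\begin{align*}
\FS(H)=\frac1k\log\Big(\frac1N\sum_j|e_j|^2_{h^k}\Big),\qquad
\LL(H)=-\frac1{kN}\log\frac{\det H}{\det\Hilb(0)} .
\end{align*}
Given $H_0$ and $H_1$, choose an $H_0$-orthonormal basis $e_j$ and real numbers $\lambda_j$ such that $e^{\lambda_j/2}e_j$ is $H_1$-orthonormal. The \emph{Bergman geodesic} $H_t$ has orthonormal basis $e^{\lambda_jt/2}e_j$. We write $v_t=\FS(H_t)$ and $v(x,z)=v_t(x)$.

The form $k\Omega_v$ is the pullback of the Fubini--Study form under the holomorphic map
\begin{align}\label{kodaira}
M\times\C\to\mathbb P^{N-1},\qquad(x,z)\mapsto[e^{\lambda_jz/2}e_j(x)] .
\end{align}
In particular $\Omega_v\geq0$, so $E(v_t)$ is convex. The function $\LL(H_t)$ is affine, with slope $\frac1{kN}\sum\lambda_j$. The functional which will count branch points is
\begin{align*}
\RR(H)=\nu(\FS(H))+\big(n(n+1)k-\bar s\big)\big(E(\FS(H))-\LL(H)\big).
\end{align*}
We put $c_n=1+\frac{n(n+1)}2$.

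The Bergman kernel expansion \cite{Zelditch,Lu} states that
\begin{align}\label{TYZ}
\rho_k:=e^{k(\FS(\Hilb(\phi))-\phi)}=1+\frac{s_\phi-\bar s}{2k}+O(k^{-2})
\end{align}
in every $C^r$ norm, uniformly for $\phi$ in compact smooth families. The next lemma is essentially a computation of Donaldson \cite{DonaldsonII}.

\begin{lemma}\label{hilblemma}
Let $\phi\in\HH$. As $k\to\infty$ we have $\FS(\Hilb(\phi))=\phi+O(k^{-2})$ in every $C^r$ norm, $\LL(\Hilb(\phi))\to E(\phi)$, and $\RR(\Hilb(\phi))\to c_n\nu(\phi)$. For every Bergman geodesic with $H_0=\Hilb(\phi)$, at $t=0$ we have $\frac d{dt}\LL(H_t)=\int\dot v_0\rho_k\MA(\phi)$ and
\begin{align*}
\Big|\frac d{dt}\big(E(v_t)-\LL(H_t)\big)\Big|+\Big|\frac d{dt}\RR(H_t)-c_n\,d\nu_\phi(\dot v_0)\Big|\le\frac Ck\int|\dot v_0|\MA(\phi),
\end{align*}
where $C$ depends only on $\phi$.
\begin{proof}
The first claim is immediate from (\ref{TYZ}). Along the path $r\phi$, with $\Delta=\tr_{\gw_{r\phi}}dd^c$,
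\begin{align*}
\frac d{dr}\LL(\Hilb(r\phi))=\int\Big(\phi-\frac1k\Delta\phi\Big)\rho_k\MA(r\phi)=\frac d{dr}\Big(E-\frac\nu{2k}\Big)(r\phi)+O(k^{-2}).
\end{align*}
Thus $\LL(\Hilb(\phi))=E(\phi)-\frac1{2k}\nu(\phi)+O(k^{-2})$, which gives both limits.

Next, $\dot v_0\rho_k=\frac1{kN}\sum\lambda_j|e_j|^2_{h^k}e^{-k\phi}$, and the integral of this function is the slope of $\LL$. Therefore at $t=0$,
\begin{align*}
\frac d{dt}\big(E(v_t)-\LL(H_t)\big)=\int\dot v_0\big(\MA(v_0)-\rho_k\MA(\phi)\big)=\frac1{2k}d\nu_\phi(\dot v_0)+O\big(k^{-2}\|\dot v_0\|_{L^1}\big).
\end{align*}
Also $\frac d{dt}\nu(v_t)=d\nu_\phi(\dot v_0)+O(k^{-2}\|\dot v_0\|_{L^1})$. The lemma follows.
\end{proof}
\end{lemma}

\begin{lemma}\label{approxlemma}
Let $u_t$ join $\phi_0,\phi_1\in\HH$, and let $H_t$ join $\Hilb(\phi_0)$ to $\Hilb(\phi_1)$. As $k\to\infty$,
\begin{align*}
\sup_{0\le t\le1}d_1(v_t,u_t)\to0,\qquad
\frac d{dt}\RR(H_t)\Big|_{t=0}^{t=1}\to c_n\BB(\phi_0,\phi_1).
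\end{align*}
\begin{proof}
We have $e^{-Ck}H_0\le H_1\le e^{Ck}H_0$, so $|\lambda_j|\le Ck$ and $|\dot v_t|\le C$. By Lemma \ref{hilblemma}, the slopes of the convex function $E(v_t)$ at $t=0$ and $t=1$ differ by $O(1/k)$. Its values there are $E(\phi_i)+O(k^{-2})$. Hence $E(v_t)$ is within $O(1/k)$ of the affine function $E(u_t)$ in $C^1[0,1]$. The envelope property of $U$ gives $v_t\le u_t+Ck^{-2}$. Theorem \ref{darvas}(1) now yields $d_1(v_t,u_t)=O(1/k)$.

Since $v_t$ is convex in $t$ and $U$ is $C^{1,1}$,
\begin{align*}
\dot v_0\le\frac{v_t-v_0}t\le\dot u_0+Ct+\frac C{k^2t}.
\end{align*}
Taking $t=1/k$ gives $\dot v_0\le\dot u_0+C/k$. The convergence of the slopes of $E$ says that $\int\dot v_0\MA(\phi_0)\to\int\dot u_0\MA(\phi_0)$. Together these imply $\dot v_0\to\dot u_0$ in $L^1$. Reversing time gives $\dot v_1\to\dot u_1$ in $L^1$, and Lemma \ref{hilblemma} gives the second limit.
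\end{proof}
\end{lemma}

\subsection{Holomorphic maps of bounded area}

We use two standard facts \cite[Ch.~4]{MS}.
\begin{itemize}
\item There is $\epsilon_0>0$ such that a holomorphic map from a disc of radius $r$ to $M$, of area $A\le\epsilon_0$, satisfies $|f'|^2\le CA/r^2$ at the center.
\item A sequence of holomorphic maps $Q\to M$ with locally bounded areas has a subsequence converging locally smoothly, off a discrete set, to a holomorphic map $Q\to M$.
\end{itemize}
For a bounded domain $Q$, let $\OO(Q)$ be the space of holomorphic maps $Q\to M$ with the metric $\int_Q\operatorname{dist}(f,g)\,dt\,dy$. By the second fact, $f\mapsto\int\chi f^*\gw$ is lower semicontinuous for $0\le\chi\in C_c^\infty(Q)$, and every set of maps with locally uniformly bounded areas is relatively compact. The evaluation maps are Borel, since $f(z)$ is the limit of the averages of $f$ over small discs in any embedding of $M$ in Euclidean space.

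\section{The Foliation Theorem}\label{folsec}

We begin with the count of branch points. Let $\Gamma_f$ denote the graph of $f$.

\begin{prop}\label{countprop}
Let $H_t$ be a Bergman geodesic. Then $\RR(t):=\RR(H_t)$ is convex. For every rectangle $Q=(a,b)\times(-\ell,\ell)$ there is a measure $\mu$ on $\OO(Q)$ such that
\begin{enumerate}
\item $|\mu|\geq1-\frac\ell\pi\big(\RR'(b)-\RR'(a)\big)$,
\item $(\ev_z)_*\mu\le\MA(v_t)$ for all $z=t+iy\in Q$,
\item $\int[\Gamma_f]\,d\mu(f)\le V^{-1}\Omega_v^n$ as currents on $M\times Q$.
\end{enumerate}
\begin{proof}
Let $\gamma_{\alpha j}$, for $1\le\alpha\le n$ and $1\le j\le N$, be independent standard complex Gaussians. Set
\begin{align*}
\sigma_\alpha(x,z)=\sum_j\gamma_{\alpha j}e^{\lambda_jz/2}e_j(x),\qquad Z=\{\sigma_1=\dots=\sigma_n=0\}\subset M\times\C .
\end{align*}
Thus $Z$ is the preimage under (\ref{kodaira}) of a uniformly distributed linear subspace of codimension $n$. Crofton's formula gives
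\begin{align}\label{crofton}
\Ex[Z]=(k\Omega_v)^n,\qquad\Ex[Z_z]=(k\gw_{v_t})^n\quad\text{for each fixed }z,
\end{align}
where $Z_z$ is the fiber over $z$.

\emph{Step 1: $Z$ is a branched cover.} The map (\ref{kodaira}) has no base points. By Sard's theorem, $Z$ is therefore almost surely a smooth curve cut out transversally.

Fix ample divisors $Y,Y'\subset M$ with no common component. A component of $Z$ contained in a fiber would give points $x\in Y$, $x'\in Y'$ and $z\in\C$ with $\sigma(x,z)=\sigma(x',z)=0$. When $x\neq x'$, very ampleness shows that these are $2n$ independent linear conditions on $\gamma$, and $(x,x',z)$ ranges over a set of dimension $2n-1$. When $x=x'$, they are $n$ conditions, and $(x,z)$ ranges over a set of dimension at most $n-1$. Both events have probability zero. So almost surely $\pi:Z\to\C$ is a branched cover of degree $q=k^nV$.

\emph{Step 2: the ramification divisor.} Along $Z$, the determinant $\Jac=\det(\del\sigma_\alpha/\del x^i)$ is a well defined holomorphic section of $K_M\otimes L^{nk}$. In local coordinates, the maximal minors of the full Jacobian matrix of $\sigma$ form a nowhere vanishing tangent field to $Z$ whose $z$-component is $\pm\Jac$. Hence the divisor of $\Jac$ is the ramification divisor $\Ram$ of $\pi$.

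Give $K_M$ the metric induced by $\gw_{v_t}$, and give $L$ the metric $he^{-v}$. The curvature of $K_M\otimes L^{nk}$ is then $\Theta_v+nk\Omega_v$. Pushing forward the Poincar\'e--Lelong formula on $Z$ gives
\begin{align}\label{PL}
\pi_*\Ram=\pi_*\big((\Theta_v+nk\Omega_v)\wedge[Z]\big)+dd^cg,\qquad g(z)=\sum_{x\in Z_z}\log\|\Jac(x,z)\|^2 .
\end{align}

\emph{Step 3: the mean of $g$ is constant.} Fix $(x,z)$. A unitary change of the basis $e^{\lambda_jz/2}e_j$ does not alter the law of $\sigma(\cdot,z)$. After such a change we obtain a basis $e_j'$ in which $e'_2,\dots,e'_N$ vanish at $x$ and $e'_{n+2},\dots,e'_N$ vanish there to second order.

The functions $w_i=e'_{i+1}/e'_1$, $1\le i\le n$, are local coordinates, and $k\gw_{v_t}=dd^c\sum|w_i|^2$ at $x$. The condition $\sigma(x,z)=0$ says that the coefficients of $e_1'$ vanish. Under this condition
\begin{align*}
\|\Jac(x,z)\|^2=(Nk)^n|\det G|^2,
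\end{align*}
where $G$ is the $n\times n$ standard Gaussian matrix of coefficients of $e_2',\dots,e'_{n+1}$. This conditional law does not depend on $(x,z)$. The Kac--Rice formula \cite[Ch.~6]{AW} therefore gives, for Borel $F\geq0$,
\begin{align*}
\Ex\sum_{x\in Z_z}F(\|\Jac\|^2)=\frac q{n!}\,\Ex\Big[|\det G|^2F\big((Nk)^n|\det G|^2\big)\Big].
\end{align*}
Taking for $F$ the positive and negative parts of the logarithm, we see that $\Ex|g(z)|$ is bounded and that $\Ex g(z)$ is independent of $z$.

We may now pair (\ref{PL}) with a test function and take expectations. By (\ref{crofton}), (\ref{push}) and the fact that $\LL(H_t)$ is affine,
\begin{align}\label{ramformula}
\Ex\,\pi_*\Ram=q\,dd^c\big(\nu-\bar sE+n(n+1)kE\big)(v_t)=\frac q{4\pi}\RR''(t)\,dt\wedge dy .
\end{align}
The left side is a positive measure, so $\RR$ is convex.

\emph{Step 4: the graphs.} Since $Q$ is simply connected, the Riemann--Hurwitz formula shows that a component of $Z\cap(M\times Q)$ of degree $m$ carries ramification at least $m-1$. If $m\geq2$, this is at least $m/2$. The components of degree one are graphs. Hence the number of graphs is at least $q-2\,(\pi_*\Ram)(Q)$. Define
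\begin{align*}
\mu=\frac1q\,\Ex\sum_f\delta_f ,
\end{align*}
where the sum runs over these graphs. Then (1) follows from (\ref{ramformula}), and (2) and (3) follow from (\ref{crofton}).
\end{proof}
\end{prop}

Next we pass to the limit.

\begin{prop}\label{limitprop}
Let $u_t$ be a geodesic in $\bar\HH$, and let $Q=(a,b)\times(-\ell,\ell)$ with $0\le a<b\le1$. Suppose there are Bergman geodesics $H^j_t$, of levels $k_j$, such that
\begin{align*}
\epsilon_j:=\sup_{0\le t\le1}d_1(v^j_t,u_t)\to0,\qquad\limsup_{j\to\infty}\frac d{dt}\RR(H^j_t)\Big|_{t=a}^{t=b}\le K .
\end{align*}
Then there is a leaf measure $\mu$ over $Q$ with $|\mu|\geq1-K\ell/\pi$.
\begin{proof}
Let $\mu_j$ be the measures given by Proposition \ref{countprop}. For $0\le\chi\in C_c^\infty(Q)$, property (3) and (\ref{push}) give
\begin{align*}
\int\Big(\int_Q\chi f^*\gw\Big)d\mu_j(f)\le\int_QE_\gw(v^j_t)\,dd^c\chi\le C_\chi .
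\end{align*}
Apply Chebyshev's inequality to a sequence of such $\chi$ exhausting $Q$. It follows that the $\mu_j$ are tight on $\OO(Q)$. A subsequence converges weakly to a measure $\mu$, and $|\mu|\geq1-K\ell/\pi$.

For $0\le F\in C_c(M\times Q)$, the function $f\mapsto\int_QF(f(z),z)\,dt\,dy$ is bounded and continuous on $\OO(Q)$. Hence property (2) passes to the limit after integration in $z$, and $(\ev_z)_*\mu\le\MA(u_t)$ for almost every $z$. Both sides are weakly continuous in $z$, so the inequality holds for all $z$.

It remains to prove that $\mu$ is concentrated on leaves. Fix $\chi$ as above. For a function $w$ on $M\times Q$, set
\begin{align*}
I_w(f)=\int_Q\chi f^*\gw+\int_Qw(f(z),z)\,dd^c\chi .
\end{align*}
If $w$ is continuous on $M\times\bar Q$, then $I_w$ is lower semicontinuous and bounded below. By property (3) and (\ref{push}),
\begin{align*}
\int I_{v^j}\,d\mu_j\le\frac1V\int_{M\times Q}\chi\,\Omega_{v^j}^{n+1}=(n+1)\int_QE(v^j_t)\,dd^c\chi .
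\end{align*}
The right side tends to zero because $E(u_t)$ is affine.

Take $\Phi$ from Theorem \ref{darvas}(3), which we may assume nondecreasing. For fixed $m$, property (2) gives
\begin{align*}
\int|I_{v^m}-I_{v^j}|\,d\mu_j\le C\Phi(\epsilon_m+\epsilon_j).
\end{align*}
Letting $j\to\infty$ and using lower semicontinuity, we find $\int I_{v^m}\,d\mu\le C\Phi(\epsilon_m)$.

The bound on the marginals of $\mu$ shows that $U(f(z),z)$ is integrable for $\mu$-almost every $f$. It also gives $\int|I_U-I_{v^m}|\,d\mu\le C\Phi(\epsilon_m)$. Letting $m\to\infty$ yields $\int I_U\,d\mu\le0$. On the other hand, $I_U(f)$ is the integral of $\chi$ against $f^*\gw+dd^cU(f(z),z)$, which is a positive measure because $U$ is $\gw$-plurisubharmonic. This measure therefore vanishes on $\{\chi>0\}$ for $\mu$-almost every $f$. Exhausting $Q$ finishes the proof.
\end{proof}
\end{prop}

For nonsmooth endpoints we cannot control the slopes of $\RR$ at $t=0,1$. We bound its values instead.

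\begin{lemma}\label{lowerlemma}
There is a constant $C_0$, depending only on $\gw$, such that for all large $k$ and all $H\geq\Hilb(0)$,
\begin{align*}
\RR(H)\geq-1+C_0\LL(H).
\end{align*}
\begin{proof}
Join $H_0=\Hilb(0)$ to $H_1=H$ by a Bergman geodesic. Every $\lambda_j$ is nonpositive, so $\dot v_0\le0$. Since $\rho_k\geq\frac12$ for large $k$, Lemma \ref{hilblemma} gives $\int|\dot v_0|\MA(0)\le-2\LL(H)$. The same lemma then gives $\frac d{dt}\RR(H_t)|_{t=0}\geq C_0\LL(H)$ and $\RR(H_0)\geq-1$. Now use the convexity of $\RR(H_t)$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{folthm}]
Let $\phi_0,\phi_1$ be the endpoints. Choose $\phi_i^j\in\HH$ converging to $\phi_i$, with $\nu(\phi_i^j)$ bounded above. After subtracting one constant from all these potentials, we may assume $\phi_i^j<0$. By the NPC property, the geodesics joining $\phi_0^j$ to $\phi_1^j$ converge to $u_t$ in $d$, uniformly in $t$.

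Let $H^j_t$ be the Bergman geodesic joining $\Hilb(\phi_0^j)$ to $\Hilb(\phi_1^j)$ at level $k_j$. By Lemmas \ref{hilblemma} and \ref{approxlemma}, we can take $k_j$ so large that $\sup_td_1(v^j_t,u_t)\to0$ and, for $i=0,1$,
\begin{align*}
H^j_i\geq\Hilb(0),\qquad\RR(H_i^j)\le A,\qquad\LL(H_i^j)\geq-A,
\end{align*}
with $A$ independent of $j$. The first of these inequalities holds for large $k_j$ because $\phi_i^j<0$.

For a linear functional $\alpha$ on sections, its squared dual norm $\sum_me^{\lambda_mt}|\alpha(e_m)|^2$ is convex in $t$. Hence $H_t^j\geq\Hilb(0)$ for all $t\in[0,1]$. By Lemma \ref{lowerlemma} and convexity, $|\RR(H_t^j)|\le A'$ on $[0,1]$, with $A'$ independent of $j$. Using convexity once more,
\begin{align*}
\frac d{dt}\RR(H^j_t)\Big|_{t=a}^{t=b}\le\frac{2A'}a+\frac{2A'}{1-b}.
\end{align*}
Proposition \ref{limitprop} now gives the leaf measure. For $t\in(a,b)$, the points $f(t)$ with $f$ a leaf contain a set of $\MA(u_t)$-measure at least $1-C\ell$. Letting $\ell\to0$ proves the last assertion.
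\end{proof}

From now on the endpoints lie in $\HH$. In a coordinate chart of $M$ we let $\varphi(x,z)$ be the sum of $U$ and a local potential for $\gw$. This function is plurisubharmonic and $C^{1,1}$, and it is harmonic along each leaf.

\begin{lemma}\label{leaflemma}
Along a leaf, the functions $p_i(z)=\frac{\del\varphi}{\del x^i}(f(z),z)$ are holomorphic, and $\dot u$ is constant.
\begin{proof}
Let $w(z)$ be holomorphic. For small real $\epsilon$, the function $\varphi(f+\epsilon w,z)-\varphi(f,z)$ is subharmonic. Dividing by $\epsilon$ and letting $\epsilon\to0$ from either side shows that $\operatorname{Re}(p_iw^i)$ is harmonic. Thus $p_i$ and $zp_i$ are harmonic, so $p_i$ is holomorphic.

The function $\del_z\big(\varphi(f(z),z)\big)=p_i(f^i)'+\frac12\dot u$ is also holomorphic. Hence $\dot u$ is both holomorphic and real along the leaf, and so it is constant.
\end{proof}
\end{lemma}

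\begin{lemma}\label{uniquelemma}
Suppose $u_{t_0}$ has a second order Taylor expansion at $x_0$, and $\gw_{u_{t_0}}(x_0)>0$. Then any two leaves through $(x_0,t_0)$ have the same germ.
\begin{proof}
Translate $z$ so that the point lies over $z=0$. If $f_1$ and $f_2$ are distinct germs, write $f_2-f_1=z^mw(z)$ with $m\geq1$ and $w(0)\neq0$. We compare their union with a smoothing of it. For small $\epsilon\in\C$ and $|z|\le r$, with $r$ small and fixed, put
\begin{align*}
g_\epsilon(z)=\sum_{\zeta(\zeta-z^m)=\epsilon}\varphi\big(f_1(z)+\zeta w(z),z\big).
\end{align*}
This function is continuous, and it is subharmonic away from finitely many points. Hence it is subharmonic. The function $g_0$ is harmonic.

On $|z|=r$ the two roots are $-\epsilon z^{-m}+O(\epsilon^2)$ and $z^m+\epsilon z^{-m}+O(\epsilon^2)$. Since $\varphi$ is $C^1$, it follows that $g_\epsilon+g_{-\epsilon}-2g_0=o(|\epsilon|)$ uniformly on this circle. By the maximum principle,
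\begin{align*}
o(|\epsilon|)\geq(g_\epsilon+g_{-\epsilon}-2g_0)(0)
&=\sum_{\zeta^4=\epsilon^2}\big(\varphi(x_0+\zeta w(0),0)-\varphi(x_0,0)\big)\\
&=4|\epsilon|\,\varphi_{i\bar j}\,w^i(0)\overline{w^j(0)}+o(|\epsilon|).
\end{align*}
This contradicts the positivity of $\gw_{u_{t_0}}(x_0)$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{smooththm}]
Part (1) follows from Lemma \ref{approxlemma} and Proposition \ref{limitprop}, with $K=c_n\BB$. Since $u_t$ is $C^{1,1}$, the hypotheses of Lemma \ref{uniquelemma} hold at $\MA(u_t)$-almost every point. Part (2) therefore follows from Theorem \ref{folthm} and Lemmas \ref{leaflemma} and \ref{uniquelemma}.
\end{proof}

\section{Rigidity results}\label{rigsec}

Throughout this section $u_t$ joins $\phi_0,\phi_1\in\HH$. We write $\xi=\dot u_0$, $\gw_t=\gw_{u_t}$ and $\varphi_0=\varphi(\cdot,0)$. We put $g_{i\bar j}=\del_i\del_{\bar j}\varphi_0$. The first step is a one-sided estimate at the boundary.

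\begin{lemma}\label{concavelemma}
In each chart of a fixed finite atlas, the functions $(u_t-\phi_0)/t$ are semiconcave, uniformly in $t\in(0,1]$. Consequently:
\begin{enumerate}
\item $\xi$ is semiconcave, and $\nabla\xi$ has bounded variation.
\item If $\xi$ is differentiable at $x$, and $x_t\to x$ as $t\to0$, then $t^{-1}\del(u_t-\phi_0)(x_t)\to\del\xi(x)$.
\item $\|\gw_t-\gw_0\|_{L^1}\le Ct$.
\end{enumerate}
\begin{proof}
Work on $D=\{|x-x_0|<1,\ 0<t<1,\ |y|<1\}$, inside a larger chart. For small $w\in\C^n$ write
\begin{align*}
\delta\varphi(x,z)=\tfrac12\big(\varphi(x+w,z)+\varphi(x-w,z)\big)-\varphi(x,z).
\end{align*}
Let $\underline\varphi=\varphi_0+t^2-A_0t$, with $A_0$ so large that $\underline\varphi\le\varphi$. This function is strictly plurisubharmonic. Put $\beta=|x-x_0|^2+|z|^2$ and $\epsilon=A_2|w|^2$, and consider
\begin{align*}
\psi=(1-\epsilon)(\varphi+\delta\varphi)+\epsilon\underline\varphi-(1-\epsilon)\delta\varphi_0-A_1|w|^2\beta .
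\end{align*}
On $\{t=0\}$ we have $\psi\le\varphi$. On the rest of $\del D$ we have $\beta\geq1$ and $|\delta\varphi-\delta\varphi_0|\le C|w|^2$, so $\psi\le\varphi$ there if $A_1$ is large. Since $\|\delta\varphi_0\|_{C^2}\le C|w|^2$, the function $\psi$ is plurisubharmonic if $A_2$ is then chosen large and $\epsilon\le\frac12$.

As $\varphi$ solves (\ref{HCMA}), the comparison principle gives $\psi\le\varphi$ on $D$. At $x=x_0$, $y=0$ this reads
\begin{align*}
(1-\epsilon)(\delta\varphi-\delta\varphi_0)\le\epsilon(\varphi-\underline\varphi)+A_1|w|^2t^2\le Ct|w|^2 ,
\end{align*}
which is the semiconcavity claimed.

The functions $(u_t-\phi_0)/t$ converge uniformly to $\xi$, so (1) and (2) are standard properties of semiconcave functions. Finally, $(1+Ct)\gw_0-\gw_t$ is a nonnegative form of total mass $O(t)$, which gives (3).
\end{proof}
\end{lemma}

Let $X_\xi$ be the real vector field whose $(1,0)$-part has components $-\frac{\sqrt{-1}}2g^{j\bar i}\del_{\bar i}\xi$. It is a constant multiple of the Hamiltonian vector field of $\xi$. It is bounded, it has bounded variation, and it is divergence free with respect to $\gw_0^n$.

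\begin{lemma}\label{boundarylemma}
Let $\mu$ be a leaf measure over $Q=(0,1)\times(-\ell,\ell)$. Every leaf over $Q$ has a Lipschitz extension to a neighborhood of $\{t=0,\ |y|\le\ell/2\}$ in $\bar Q$. For $|y|\le\ell/2$ we have $(\ev_{iy})_*\mu\le\MA(\phi_0)$. For $\mu$-almost every $f$, the curve $y\mapsto f(iy)$ is an integral curve of $X_\xi$.
\begin{proof}
Let $\eta(z)$ be the $(1,0)$-form $\del(u_t-\phi_0)$ at the point $f(z)$. Since $U$ is $C^{1,1}$, we have $|\eta|\le Ct$. Locally $\eta_i=p_i-(\del_i\varphi_0)\circ f$, so Lemma \ref{leaflemma} gives
\begin{align}\label{etaeq}
\del_{\bar z}\eta_i=-g_{i\bar j}\overline{(f^j)'},\qquad\del_z\del_{\bar z}\eta_i=O(|f'|^2).
\end{align}
Taking norms with respect to $g$, we obtain for small $t$
\begin{align*}
\del_z\del_{\bar z}|\eta|^2\geq|f'|^2+|\del_z\eta|^2-C|\eta|\,|f'|\big(|f'|+|\del_z\eta|\big)\geq\tfrac12|f'|^2 .
\end{align*}
Integrate this against a cutoff function on the disc of radius $t/2$ about $z$. We find that $f$ has area at most $Ct^2$ on the concentric disc of radius $t/4$. The mean value inequality then gives $|f'(z)|\le C$ for small $t$ and $|y|\le3\ell/4$. This proves the first assertion, and the second follows by letting $t\to0$.

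Near the boundary, $p$ is Lipschitz as well. Hence $f'$ and $p'$ are locally bounded holomorphic functions, and they have limits as $t\to0$ for almost every $y$. Thus $\frac d{dy}f(iy)=\sqrt{-1}f'(iy)$ almost everywhere. Likewise $\del_y\eta\to0$ for almost every $y$, since $\eta$ vanishes on $\{t=0\}$. For such $y$, (\ref{etaeq}) gives
\begin{align*}
\lim_{t\to0}\frac{\eta_i(t+iy)}t=\lim_{t\to0}\del_t\eta_i=-2g_{i\bar j}\overline{(f^j)'(iy)} .
\end{align*}
The marginals of $\mu$ are absolutely continuous. By Fubini's theorem, for $\mu$-almost every $f$ the function $\xi$ is therefore differentiable at $f(iy)$ for almost every $y$. At such points the left side equals $\del_i\xi$, by Lemma \ref{concavelemma}(2). Hence $\frac d{dy}f(iy)=X_\xi(f(iy))$.
\end{proof}
\end{lemma}

We combine this with Ambrosio's uniqueness theorem.

\begin{thm}[\cite{Ambrosio,AC}]\label{ambrosio}
Let $X$ be a bounded vector field on $\mathbb R^m$, locally of bounded variation and with bounded divergence. Let $\lambda$ be a finite measure on $C([0,T],\mathbb R^m)$ which is concentrated on integral curves of $X$. Suppose that its time marginals are bounded by a fixed multiple of Lebesgue measure. Then $\lambda$ is concentrated on a Borel set of curves with pairwise distinct initial points.
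\end{thm}

\noindent The theorem applies to $X_\xi$ on $M$ for small $T$. Indeed, the curves have bounded speed, so we may partition them according to their initial points and cut off $X_\xi$ in a chart.

\begin{proof}[Proof of Theorem \ref{cauchythm}]
Fix a small $\ell$. By Theorem \ref{smooththm} there are leaf measures $\mu$ for $u$ and $\tilde\mu$ for $\tilde u$ over $(0,1)\times(-\ell,\ell)$, each of mass at least $1-C\ell$. By Lemma \ref{boundarylemma}, their boundary curves are integral curves of the same field $X_\xi$.

Apply Theorem \ref{ambrosio} to the image of $\mu+\tilde\mu$ under $f\mapsto f(i\,\cdot)|_{[0,T]}$. A holomorphic map is determined by its continuous boundary values on an arc. Therefore $\ev_0$ is injective on a set of full $(\mu+\tilde\mu)$-measure. Consequently the common part $\mu\wedge\tilde\mu$ has the same mass as $(\ev_0)_*\mu\wedge(\ev_0)_*\tilde\mu$. Both of the latter measures are bounded by the probability measure $\MA(\phi_0)$, so
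\begin{align*}
|\mu\wedge\tilde\mu|\geq1-2C\ell .
\end{align*}

Almost every $f$, with respect to $\mu\wedge\tilde\mu$, is a leaf of both geodesics. Along it $U-\tilde U$ is harmonic. It is also $O(t^2)$, since both geodesics are $C^{1,1}$ and have the same Cauchy data. By Schwarz reflection it vanishes identically.

Thus for each $t\in(0,1)$, the set $\{u_t=\tilde u_t\}$ has measure at least $1-2C\ell$ for both $\MA(u_t)$ and $\MA(\tilde u_t)$. Letting $\ell\to0$ and using Theorem \ref{darvas}(2) gives $u_t=\tilde u_t$. Finally let $t\to1$.
\end{proof}

For Theorem \ref{equalitythm} we need a lower bound for the second variation of $\nu$ at the initial point. Below, integrals with no indicated measure are taken against $\MA(\phi_0)$. We write $\Delta=\tr_{\gw_0}dd^c$, $\rho=\Ric(\gw_0)$, $|\nabla\xi|^2=\tr_{\gw_0}(d\xi\wedge d^c\xi)$ and $\rho(\nabla\xi,\nabla\xi)=\langle\rho,d\xi\wedge d^c\xi\rangle$.

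\begin{lemma}\label{secondlemma}
For every smooth function $a$,
\begin{align*}
\liminf_{t\to0}\frac{\nu(u_t)-\nu(\phi_0)-t\,d\nu_{\phi_0}(\xi)}{t^2}\geq\int\Big(\xi\Delta a-\frac12a^2-\frac12\rho(\nabla\xi,\nabla\xi)\Big).
\end{align*}
\begin{proof}
Write $w=u_t-\phi_0=t\xi+t^2r_t$. By Lemma \ref{concavelemma}, as $t\to0$ we have $\gw_t\to\gw_0$ and $t^{-1}dw\to d\xi$ in $L^1$. Both families are uniformly bounded.

We first show that $r_t\to\frac12|\nabla\xi|^2$ weakly. The geodesic equation reads
\begin{align*}
\ddot u\,\gw_t^n=n\,d\dot u\wedge d^c\dot u\wedge\gw_t^{n-1}\quad\text{almost everywhere.}
\end{align*}
Hence $\|\ddot u_t-|\nabla\dot u_t|^2\|_{L^1}\le Ct$ for almost every $t$. Also $d\dot u_t\to d\xi$ weakly in $L^2$, and $r_t=t^{-2}\int_0^t(t-\sigma)\ddot u_\sigma\,d\sigma$. Weak lower semicontinuity gives
\begin{align*}
\liminf_{t\to0}\int F\,r_t\geq\frac12\int F\,|\nabla\xi|^2\quad\text{for continuous }F\geq0 .
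\end{align*}
On the other hand, integration by parts gives
\begin{align*}
E(u_t)-E(\phi_0)=\int w-\frac{t^2}2\int|\nabla\xi|^2+o(t^2),
\end{align*}
and the left side equals $t\int\xi$. Thus $\int r_t\to\frac12\int|\nabla\xi|^2$. These two facts give the weak convergence.

Now use (\ref{chenformula}) with $\gw_0$ as reference metric. Integrating by parts in its last term,
\begin{align*}
\frac1V\sum_{j=0}^{n-1}\int_Mw\,\rho\wedge\gw_t^j\wedge\gw_0^{n-1-j}
&=\int w\,s_{\phi_0}-\frac{t^2}2\int\big(s_{\phi_0}|\nabla\xi|^2-\rho(\nabla\xi,\nabla\xi)\big)+o(t^2)\\
&=t\int\xi\,s_{\phi_0}+\frac{t^2}2\int\rho(\nabla\xi,\nabla\xi)+o(t^2).
\end{align*}
Therefore
\begin{align*}
\nu(u_t)-\nu(\phi_0)-t\,d\nu_{\phi_0}(\xi)=\int\log\frac{\gw_t^n}{\gw_0^n}\MA(u_t)-\frac{t^2}2\int\rho(\nabla\xi,\nabla\xi)+o(t^2).
\end{align*}
By Jensen's inequality, the entropy on the right is at least $t\int a\MA(u_t)-\log\int e^{ta}$. Finally,
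\begin{align*}
\int a\MA(u_t)=\int a+t\int\xi\Delta a+o(t),\qquad
\log\int e^{ta}\le t\int a+\frac{t^2}2\int a^2+o(t^2).
\end{align*}
Substituting these proves the lemma.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{equalitythm}]
Suppose $\BB=0$. By Theorem \ref{smoothgeod}, $\nu(u_t)=\nu(\phi_0)+t\,d\nu_{\phi_0}(\xi)$. Lemma \ref{secondlemma} then gives
\begin{align*}
\int(2\xi\Delta a-a^2)\le\int\rho(\nabla\xi,\nabla\xi)
\end{align*}
for all smooth $a$. Hence $\Delta\xi\in L^2$, so $\xi\in W^{2,2}$, and
\begin{align*}
\int(\Delta\xi)^2\le\int\rho(\nabla\xi,\nabla\xi).
\end{align*}
By Bochner's formula, the left side minus the right side equals $\int|\bar\del\nabla^{1,0}\xi|^2$. So $\nabla^{1,0}\xi$ is holomorphic, and $\xi$ is smooth.

Now let $\xi$ be smooth with real holomorphic gradient. Let $g_t$ be the flow of the constant multiple of $\nabla\xi$ whose Lie derivative of $\gw_0$ is $dd^c\xi$. By \cite{Mabuchi},
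\begin{align*}
\tilde u_t=\phi_0+\int_0^t\xi\circ g_\sigma\,d\sigma
\end{align*}
is a smooth geodesic with $\gw_{\tilde u_t}=g_t^*\gw_0$. It has the same initial velocity as $u_t$, so $\phi_1=\tilde u_1$ by Theorem \ref{cauchythm}, and $u_t=\tilde u_t$. In particular $\gw_{\phi_1}=g_1^*\gw_{\phi_0}$ and $\dot u_1=\xi\circ g_1$. Changing variables by $g_1$ gives $d\nu_{\phi_1}(\dot u_1)=d\nu_{\phi_0}(\xi)$, that is, $\BB=0$.
\end{proof}

\end{document}
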